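# No Logic Captures Order-Invariant First-Order Logic

Claude

*Autonomous unpublished manuscript*

**Abstract.** A logic for LOGSPACE or PTIME is, in effect, an effective syntax for the order-invariant sentences of deterministic transitive closure logic or of fixed-point logic. We prove, without any complexity-theoretic assumption, that first-order logic has no such syntax. No recursively enumerable set of order-invariant sentences defines all order-invariant first-order properties of graphs. This remains true if the sentences in the set may use addition, and also if they may use modular counting or arbitrary regular quantifiers.

Consequently, order-invariant first-order logic has no complete problem under first-order reductions. Moreover, for every consistent axiomatisable extension of Peano arithmetic, it contains a property none of whose definitions is provably order-invariant.

## 1. Introduction

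Fagin's characterisation of NP [10] holds on all finite structures. The characterisations of PTIME by fixed-point logic FP [19, 30] and of LOGSPACE by deterministic transitive closure logic DTC [20] need a linear order on the input. Chandra and Harel [5] asked whether this order can be dispensed with. Gurevich [17] defined what should count as a logic for this purpose, and conjectured that no logic captures PTIME.

Positive answers are known on restricted classes. Fixed-point logic with counting captures PTIME on classes with an excluded minor [14]. The limited recursion logic LREC₌ of Grohe, Grußien, Hernich and Laubner [15] captures LOGSPACE on trees and on interval graphs. The known unconditional negative results each eliminate one candidate. Examples are fixed-point logic with counting [4], LREC₌ [7], choiceless logarithmic space [13], rank logic [22] and choiceless polynomial time [27]. A proof that *every* candidate fails would separate LOGSPACE or PTIME from NP.

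The question can be asked for any logic $\mathsf L$ that has access to an order. Call a sentence *order-invariant* if its truth never depends on the order chosen. Is there a recursively enumerable set of order-invariant $\mathsf L$-sentences that defines every property defined by an order-invariant $\mathsf L$-sentence? For DTC and FP, this asks for a logic capturing LOGSPACE and PTIME.

Its most basic instance is first-order logic FO. Gurevich showed that order-invariant FO is more expressive than FO without order, and that invariance is undecidable (see [21, Chapter 5] and the survey [28]). Undecidability does not answer the question, since one sentence per property is enough. Indeed, the answer is positive on trees [3] and on structures of bounded tree depth [8]. To our knowledge, it has remained open on general structures.

We prove that the answer for FO is negative. This is, as far as we know, the first unconditional theorem of the kind conjectured by Gurevich. The proof also applies to FO with addition, to FO with modular counting, and to FO with quantifiers for all regular languages. With both addition and multiplication built in, FO and the last two logics capture uniform AC⁰, ACC⁰ and NC¹ [1]. We do not settle the question for LOGSPACE or PTIME. As we explain in the conclusion, even admitting multiplication would require a separation of complexity classes.

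The proof has two parts. First, we find a first-order sentence $\varphi$ that no order-invariant sentence can imitate, even if agreement is required only on the structures where $\varphi$ happens to be invariant. Second, we show that every recursively enumerable property of a structure can be certified by additional elements. First-order logic can check such a certificate, but an invariant sentence learns nothing from it.

Given a Turing machine $M$, we then certify the statement "$\varphi$ is invariant on this structure, or $M$ halts". If $M$ does not halt, the sentence "the certificate is valid and $\varphi$ holds" is order-invariant. An equivalent sentence whose invariance is guaranteed turns out to give a finite proof that $M$ does not halt.

Several ingredients have precedents. Our twisting lemma is a variant of the locality theorem of Grohe and Schwentick [16] and of its versions for modular counting [18, 26]. The twisted structures are in the tradition of [4]. Grädel and Gurevich [12] used Matiyasevich's theorem to describe recursively enumerable classes of weighted structures. Adding a disjunct that allows certificates to be forged is a device from zero-knowledge proofs [11]. Connections between logics for complexity classes and halting problems were developed in [6, 25]. An effective syntax for a different semantic class, the finite queries over certain infinite domains, was ruled out in [29].

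Section 2 fixes notation, and Section 3 states the main theorem and its consequences. Section 4 develops two tools for structures that are arranged in layers. The sentence $\varphi$ is constructed in Section 5 and the certificates in Section 6. Section 7 completes the proof, and we end with some open problems.

## 2. Basic Definitions

Vocabularies are finite and relational. A structure $A$ has a finite non-empty universe $V(A)$. Graphs are undirected and simple. An *ordered structure* is a pair $(A,<)$, where $<$ is a linear order of $V(A)$. Formulae may always use the symbol $<$.

The logic FO[+] extends FO by a relation for addition, the elements being identified with their positions $0,\dots,|V(A)|-1$.

The logic FO+REG extends FO by *regular quantifiers*. If $K\subseteq(\{0,1\}^k)^*$ is a regular language, given by an automaton, then
$$Q_K\,y\,(\varphi_1,\dots,\varphi_k)$$
is a formula. To evaluate it, let $y$ run through the universe in increasing order and write down the vectors of truth values of $\varphi_1,\dots,\varphi_k$. The formula holds if the resulting word is in $K$. Ordinary quantifiers are special cases, and so are the modular counting quantifiers of FO+MOD. Equivalently, FO+REG can multiply, in increasing order of $y$, elements of a finite monoid that depend definably on $y$.

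A sentence $\psi$ is *invariant on $A$* if it has the same truth value in all ordered structures $(A,<)$. We then write $A\models\psi$ if this value is true. A sentence is *order-invariant* if it is invariant on all structures of its vocabulary. For sentences about graphs, we only require invariance on graphs.

A *lexicographic interpretation* builds one ordered structure from another, $(A,<)$. The new universe is the concatenation of finitely many definable sets. Each of them is a subset of a product whose factors are $V(A)$ or fixed finite ordered sets, and is ordered lexicographically. The new relations are definable as well.

**Lemma 2.1.** *Given a lexicographic interpretation $\Gamma$ and an FO+REG-sentence $\psi$, one can compute an FO+REG-sentence that holds in $(A,<)$ if and only if $\psi$ holds in $\Gamma(A,<)$.*

*Proof.* Replace variables by tuples, using case distinctions for the fixed finite sets. A monoid product over a lexicographically ordered set of tuples is an iterated product over the coordinates. Tuples outside the set contribute the neutral element. ∎

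## 3. Effective Syntax for Order-Invariant Properties

We use Gurevich's notion of a logic [17], in the following form.

**Definition 3.1.** A logic *captures order-invariant* $\mathsf L$ on graphs if

1. its set of sentences is decidable;
2. its sentences define exactly the graph properties defined by order-invariant $\mathsf L$-sentences; and
3. an algorithm translates each of its sentences into an equivalent order-invariant $\mathsf L$-sentence.

A set $\Psi$ of order-invariant sentences *covers* FO if every order-invariant FO-sentence is equivalent to a member of $\Psi$.

Condition (3) corresponds to the usual requirement that sentences of a logic for LOGSPACE can be compiled into logspace machines. Without it there is a trivial solution. One reads an arbitrary sentence $\psi$ as "$\psi$ is invariant on all graphs up to the present size, and $\psi$ holds". This defines either the intended property or one with only finitely many models up to isomorphism.

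**Theorem 3.2.** *Let $\Psi$ be a set of order-invariant sentences about graphs, each of which belongs to FO+REG or to FO[+]. If $\Psi$ covers FO, then the halting problem is Turing reducible to $\Psi$, and $\Psi$ is not recursively enumerable.*

The bound on the Turing degree is optimal, since the set of all order-invariant sentences is co-recursively enumerable. Applying the theorem to the translations provided by condition (3), we obtain:

**Corollary 3.3.** *No logic captures order-invariant FO, FO+MOD, FO+REG or FO[+] on graphs.*

**Corollary 3.4.** *Order-invariant FO is not equivalent to an extension of order-free first-order logic by finitely many vectorised Lindström quantifiers. It has no complete problem under order-free first-order reductions.*

*Proof.* Otherwise, fix an order-invariant FO-sentence for each of the finitely many classes involved. An application of a quantifier or of a reduction can be replaced by that sentence, evaluated in the interpreted structure under the lexicographic order. If the interpretation forms a quotient, use least representatives. This gives a recursively enumerable set that covers FO. ∎

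**Corollary 3.5.** *Let $T$ be a consistent, recursively axiomatised extension of Peano arithmetic. There is an order-invariant first-order graph property such that $T$ does not prove the order-invariance of any FO-sentence defining it.*

*Proof.* Order-invariance is a $\Pi_1$-statement, so $T$ proves it only when it is true. The sentences for which $T$ proves it form a recursively enumerable set, which cannot cover FO. ∎

## 4. Layered Structures

A *layering* of a structure $A$ is a partition of $V(A)$ into non-empty sets $V_0,\dots,V_m$ such that every tuple in every relation of $A$ lies within one layer or within two consecutive layers. An order is *compatible* with the layering if $V_0<\dots<V_m$.

Under a compatible order, a formula sees a layered structure much as a finite automaton sees a word. This holds however large the layers are.

### 4.1. Traces

Fix a layering, a compatible order and a tuple $\bar a$ of elements. The *window* of radius $r$ around $j$ is the ordered substructure induced on the layers $V_i$ with $|i-j|\le r$. It is expanded by a unary relation for each offset $i-j$, marking the layer $V_i$. It also has a unary relation for each entry of $\bar a$, which marks that entry if it lies in the window and is empty otherwise.

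Let $\Delta$ be a finite set of FO+REG-sentences about windows. The *$(r,\Delta)$-trace* of $(A,\bar a)$ is the word of length $m+1$ whose $j$th letter is the set of sentences in $\Delta$ that hold in the window of radius $r$ around $j$.

**Lemma 4.1.** *From an FO+REG-formula $\psi(\bar x)$ one can compute $r\ge1$, $\Delta$ and a regular language $L$ with the following property. In every layered structure with a compatible order, $\psi(\bar a)$ holds if and only if the $(r,\Delta)$-trace of $(A,\bar a)$ belongs to $L$.*

*Proof.* We use induction on $\psi$. A relational atom holds if and only if some window of radius 1 contains all its arguments and satisfies it. An atom $x=y$ or $x<y$ is decided within a window if its arguments lie in the same layer, and otherwise by the positions of their layers.

A window is definable in every larger window with the same centre. Hence finitely many formulae can be given a common $r$ and $\Delta$. This takes care of Boolean connectives.

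Let $\psi=Q_K\,y\,(\varphi_1,\dots,\varphi_k)$. Choose $r$, $\Delta$ and a homomorphism $h$ into a finite monoid $S$ such that the image of the trace of $(A,\bar ab)$ determines the truth values of all $\varphi_i(\bar a,b)$. Let $g$ be a homomorphism into a finite monoid $T$ that recognises $K$.

For $b\in V_j$, write the trace of $(A,\bar ab)$ as $u_jv_bu'_j$, where $v_b$ consists of the letters at distance at most $r$ from position $j$. The windows described by $u_j$ and $u'_j$ do not contain $b$. So these two words depend only on $j$, and can be read off the windows of $(A,\bar a)$. The word $v_b$ is definable from $b$ in the window of radius $2r$ around $j$.

For $s,s'\in S$, each $b\in V_j$ yields a vector of truth values, namely the one that belongs to $s\,h(v_b)\,s'$. Let $\gamma_j(s,s')\in T$ be the product of the $g$-images of these vectors, in increasing order of $b$. Finitely many sentences about the window of radius $2r$ around $j$ determine the function $\gamma_j$. Thus, for a suitable $\Delta'$, the $(2r,\Delta')$-trace of $(A,\bar a)$ provides the functions $\gamma_j$ as well as the letters of all $u_j$ and $u'_j$.

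Now $\psi(\bar a)$ holds if and only if
$$\prod_{j=0}^m\gamma_j\bigl(h(u_j),h(u'_j)\bigr)\in g(K).$$
A nondeterministic automaton can guess the values $h(u_j)$ and $h(u'_j)$, verify them, and compute this product. ∎

We shall repeatedly use the following fact. In a monoid with $s$ elements, $f^k=f^{k+s!}$ for every element $f$ and every $k\ge s$.

### 4.2. Twisting

Let $V_0,\dots,V_m$ be a layering of $A$. A *twist* is an automorphism $\theta$ of the substructure induced on $V_1\cup\dots\cup V_{m-1}$ that maps every layer to itself. The structure $A^\theta$ is obtained from $A$ by applying $\theta$ to the $V_1$-entries of every tuple that meets both $V_0$ and $V_1$.

**Lemma 4.2.** *From an order-invariant FO+REG-sentence $\psi$ one can compute an odd prime $t$ and a number $m_0$ with the following property. If $A$ has a layering with $m\ge m_0$, and $\theta$ is a twist with $\theta^t=\mathrm{id}$, then $A\models\psi$ if and only if $A^\theta\models\psi$.*

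*Proof.* Take $r,\Delta,L$ from Lemma 4.1, and let $h$ be a homomorphism into a finite monoid that recognises $L$. Let $s$ be the size of the monoid, let $t>s$ be an odd prime, and put $N:=s+t\cdot s!$. Fix a compatible order.

For $\varepsilon\in\mathbb N^{m-1}$, define $A_\varepsilon$ as follows. For each $1\le i<m$, apply $\theta^{\varepsilon_i}$ to the $V_i$-entries of all tuples that meet both $V_{i-1}$ and $V_i$. Put $k:=\sum_i\varepsilon_i$. Consider the map that acts as $\theta^{\varepsilon_{i+1}+\dots+\varepsilon_{m-1}}$ on $V_i$ for $1\le i<m$, and fixes $V_0$ and $V_m$ pointwise. It is an isomorphism from $A_\varepsilon$ to $A^{\theta^k}$. Since $\psi$ is order-invariant, its truth value in $A_\varepsilon$ depends only on $k$ modulo $t$.

The entry $\varepsilon_i$ affects only the letters of the trace at positions $i-r,\dots,i+r-1$. We vary only the entries for which $i$ is an odd multiple of $r$, and keep the others zero. These entries control consecutive disjoint *segments* of the trace. Call a segment *active* if its entry is 1, and *inactive* if it is 0.

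Colour each pair $a<b$ of segments by a pair $(e,f)$. Here $e$ is the $h$-image of segments $a,\dots,b-1$ when all are inactive, and $f$ is their image when only $a$ is active. By Ramsey's theorem, if $m$ exceeds a computable bound, there are segments $a_0<\dots<a_N$ all of whose pairs have the same colour $(e,f)$. In particular, $fe=f$.

For $1\le k\le N$, make exactly $a_0,\dots,a_{k-1}$ active. The trace then has image
$$xf^ke^{N-k}y=xf^ky,$$
where $x$ and $y$ do not depend on $k$. Hence $\psi$ has the same truth value for
$$k=s,\ s+s!,\ \dots,\ s+(t-1)s!.$$
These numbers represent all residues modulo $t$, including 0 and 1. ∎

## 5. A Sentence Without an Invariant Completion

Throughout the rest of the paper, let $\sigma=\{R\}$ with $R$ ternary. Let
$$\mathrm{low}(x):=\forall y\,\bigl(R(x,x,y)\to x\le y\bigr)$$
and
$$\varphi:=\exists e\,\Bigl(\exists x\exists y\,\bigl(e\ne x\wedge R(e,x,y)\bigr)\ \wedge\ \forall x\forall y\,\bigl(R(e,x,y)\to(\mathrm{low}(x)\leftrightarrow\mathrm{low}(y))\bigr)\Bigr).$$

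**Theorem 5.1.** *No order-invariant FO+REG-sentence agrees with $\varphi$ on all $\sigma$-structures on which $\varphi$ is invariant.*

In the structures we use, an order amounts to a colouring of a hypergraph, and $\varphi$ looks for a monochromatic hyperedge of a certain kind. Every colouring has a monochromatic hyperedge, but no particular hyperedge needs to be monochromatic. This allows us to alter the hyperedges one at a time without an invariant sentence noticing.

We need the following result.

**Theorem 5.2** (Erdős and Hajnal [9]). *For all $\ell,t,g\ge2$ there is a finite $\ell$-uniform hypergraph whose incidence graph has no cycle of length at most $g$, and in which every colouring of the vertices with $t$ colours has a monochromatic hyperedge.*

*Proof of Theorem 5.1.* Let $\psi$ be an order-invariant FO+REG-sentence over $\sigma$. Take a new unary symbol $H$ and a new binary symbol $S$. Obtain $\psi'$ from $\psi$ by replacing each atom $R(x,y,z)$ with
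$$R(x,y,z)\vee\bigl(H(x)\wedge S(y,z)\bigr).$$
Then $\psi'$ is order-invariant. Let $t$ and $m:=m_0\ge 2$ be given by Lemma 4.2 for $\psi'$. Choose a hypergraph $(X,\mathcal E)$ by Theorem 5.2, with this $t$ and with $\ell=g=4m+2$. Fix an enumeration $x_1,\dots,x_\ell$ of each hyperedge.

For $Z\subseteq\mathcal E$, we define a structure $A_Z$ with universe $(X\times\mathbb Z_t)\uplus\mathcal E$. The *fibre* of $x\in X$ is $\{x\}\times\mathbb Z_t$. The relation $R$ contains $(a,a,b)$ whenever $a$ and $b$ lie in the same fibre. For each hyperedge $e=\{x_1,\dots,x_\ell\}$ and each $c\in\mathbb Z_t$, it also contains
$$\bigl(e,(x_i,c),(x_{i+1},c)\bigr)\quad(1\le i<\ell)\qquad\text{and}\qquad\bigl(e,(x_\ell,c),(x_1,c+z_e)\bigr).$$
Here $z_e=1$ if $e\in Z$, and $z_e=0$ otherwise. We call the triples of the last kind *closing*.

An order of $A_Z$ colours each $x\in X$ with the second coordinate of the least element of its fibre. The sentence $\varphi$ holds exactly if some hyperedge outside $Z$ is monochromatic. Thus $\varphi$ is true in $A_\emptyset$ under all orders, and false in $A_{\mathcal E}$ under all orders. The theorem therefore follows from the next claim.

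**Claim.** *For all $Z\subseteq\mathcal E$ and $e\in\mathcal E\setminus Z$, we have $A_Z\models\psi$ if and only if $A_{Z\cup\{e\}}\models\psi$.*

*Proof.* Let $e=\{x_1,\dots,x_\ell\}$. Obtain $B$ from $A_Z$ by deleting all triples $(e,a,b)$ from $R$, putting the pairs $(a,b)$ into $S$, and setting $H=\{e\}$. Obtain $B'$ from $A_{Z\cup\{e\}}$ in the same way. It suffices to show that $B$ and $B'$ agree on $\psi'$.

Measure distances in the Gaifman graph of $B$, ignoring the pairs of $S$ that come from closing triples. Let $F$ and $F'$ be the fibres of $x_1$ and $x_\ell$. We first show that their distance exceeds $2m$.

Let $\Gamma$ be the incidence graph of the hypergraph, with the node $e$ deleted and the path $x_1x_2\dots x_\ell$ added. If the distance were at most $2m$, then $\Gamma$ would contain a path of length at most $4m$ from $x_1$ to $x_\ell$. This path cannot consist of added edges only, since $\ell-1>4m$. A maximal subpath without added edges joins two distinct vertices of $e$. Together with the node $e$, it forms a cycle of length at most $4m+2$ in the incidence graph, which is impossible.

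Let $V_0:=F\cup F'$. For $0<j<m$, let $V_j$ consist of the elements at distance $j$ from $V_0$, and let $V_m$ contain all remaining elements. This is a layering of $B$. The layers $V_1,\dots,V_{m-1}$ split into a part near $F$ and a part near $F'$, and no tuple meets both parts.

The shift $\vartheta\colon(x,c)\mapsto(x,c+1)$, which fixes all hyperedges, is an automorphism of $B$ and preserves the distances from $F$ and $F'$. Let $\theta$ act as $\vartheta$ on the part near $F$, and as the identity on the part near $F'$. Then $\theta$ is a twist with $\theta^t=\mathrm{id}$. By Lemma 4.2, $B$ and $B^\theta$ agree on $\psi'$.

Finally, apply $\vartheta$ to the elements of $F$ in $B^\theta$, fixing everything else. This restores the original tuples between $F$ and $V_1$. It changes each closing pair $((x_\ell,c),(x_1,c))$ into $((x_\ell,c),(x_1,c+1))$. Hence $B^\theta\cong B'$. ∎

This completes the proof of Theorem 5.1. ∎

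## 6. Hidden Certificates

In this section, $\mathcal K$ is an isomorphism-closed class of $\sigma$-structures, given by an algorithm that enumerates it. We shall enlarge each member of $\mathcal K$ by a certificate of membership. The *base* of a structure with a unary relation $U\neq\emptyset$ is the $\sigma$-structure induced on $U$.

**Theorem 6.1.** *From $\mathcal K$ one can compute a vocabulary $\tau\supseteq\{R,U\}$ and an order-free first-order $\tau$-sentence $\alpha$ with the following properties.*

1. *The base of every model of $\alpha$ belongs to $\mathcal K$.*
2. *From every order-invariant FO+REG-sentence $\psi$ over $\tau$ one can compute an FO+REG-sentence $\psi^*$ over $\sigma$ such that every $A\in\mathcal K$ is the base of a model $C$ of $\alpha$ with*
$$(A,<)\models\psi^*\iff C\models\psi\qquad\text{for all orders $<$ of $A$.}$$

We first express membership in $\mathcal K$ by a single equation between cardinalities. First-order logic can check a bijection witnessing this equation. The cardinalities themselves stay hidden, because they are large, have prescribed residues, and are compared along long paths.

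### 6.1. Weight Polynomials

A *weighting* of a $\sigma$-structure $A$ consists of a finite non-empty set $J$ and functions $w_1,\dots,w_k$ from $V(A)^3\times J$ to the positive integers.

A *monomial* is a sum, over finitely many variables ranging over $V(A)$ or $J$, of a product of factors of the forms
$$w_i(x,y,z,j),\qquad[R(x,y,z)],\qquad[x=y].$$
Brackets denote truth values 0 and 1. A *weight polynomial* is an integer linear combination of monomials. Every expression built from these factors by ring operations and summation, with all variables bound, expands to a weight polynomial.

We use the effective form of the Davis–Putnam–Robinson–Matiyasevich theorem [24]. From a recursively enumerable set $D\subseteq\mathbb Z^d$ one can compute an integer polynomial $f$ such that $\bar d\in D$ if and only if $f(\bar d,\bar y)=0$ has an integer solution $\bar y$.

**Lemma 6.2.** *From $\mathcal K$ one can compute $k$ and a weight polynomial $p$ with the following properties.*

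1. *If $p$ vanishes under some weighting of $A$, then $A\in\mathcal K$.*
2. *Given $P\ge1$, one can compute a set $J$ and residues $c(i,j)$ modulo $P$ such that every $A\in\mathcal K$ has a weighting with index set $J$ under which $p$ vanishes and*
$$w_i(\bar x,j)\ge P,\qquad w_i(\bar x,j)\equiv c(i,j)\pmod P\qquad\text{for all }i,\bar x,j.$$

*Proof.* The *code* of a $\sigma$-structure on $\{0,\dots,n-1\}$ is the sum of the numbers $2^{a+nb+n^2c}$ over its triples $(a,b,c)\in R$. Let $D$ consist of the tuples
$$(n,\ u,\ G,\ ua,\ ub,\ uc,\ g,\ \delta)$$
that satisfy the following conditions:

- $n,u\ge1$ and $a,b,c\in\{0,\dots,n-1\}$;
- $\delta=[a=b]$ and $g=u\cdot2^{a+nb+n^2c}$;
- $G/u$ is the code of a member of $\mathcal K$ on $\{0,\dots,n-1\}$.

This set is recursively enumerable. Let $f(\bar d,y_1,\dots,y_h)$ be a polynomial representing it.

Introduce integer-valued functions $\lambda_0,g_0,s,y_1,\dots,y_h$ on $V(A)^3\times J$. Each stands for the difference of two weight functions reserved for it. With one further weight function $w_1$, put
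$$n:=\sum_x1,\qquad u:=\sum_{\bar x,j}w_1(\bar x,j),\qquad\lambda(x):=\sum_{y,z,j}\lambda_0(x,y,z,j),$$
$$g(\bar x):=\sum_jg_0(\bar x,j),\qquad G:=\sum_{\bar x}[R(\bar x)]\,g(\bar x).$$
For $\bar x=(x,y,z)$, let
$$\bar d(\bar x):=\bigl(n,u,G,\lambda(x),\lambda(y),\lambda(z),g(\bar x),[x=y]\bigr).$$
Our polynomial is
$$p:=\sum_{\bar x}\Bigl(\Bigl(u-\sum_js(\bar x,j)\Bigr)^2+\sum_js(\bar x,j)^2\,f\bigl(\bar d(\bar x),\bar y(\bar x,j)\bigr)^2\Bigr).$$

*Ad (1):* Suppose that $p$ vanishes. Since $u>0$, for every $\bar x$ there is a $j$ with $s(\bar x,j)\ne0$. Hence $\bar d(\bar x)\in D$ for all $\bar x$. It follows that $\lambda/u$ is a bijection from $V(A)$ to $\{0,\dots,n-1\}$, and that $G/u$ is the code of the image of $A$. Thus $A\in\mathcal K$.

*Ad (2):* Let $J:=(\mathbb Z_P)^h$, and let $w_1$ be constantly $P$. Then $P$ divides $u$. Number the elements of $A$, and choose $\lambda_0$ and $g_0$, with all values divisible by $P$, such that every $\bar d(\bar x)$ lies in $D$.

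For each $\bar x$, choose a solution of $f(\bar d(\bar x),\bar y)=0$, and let $j_{\bar x}\in J$ be its residue. Let $\bar y(\bar x,j_{\bar x})$ be this solution, and put $s(\bar x,j_{\bar x}):=u$. For $j\ne j_{\bar x}$, put $s(\bar x,j):=0$, and let $\bar y(\bar x,j)$ be any vector with residue $j$. Then $p$ vanishes.

Represent each integer value as a difference $w-w'$ with $w,w'\ge P$ and $P\mid w'$. The residue of every weight then depends only on its index $i$ and on $j$. ∎

### 6.2. Checking the Equation

The *island* $B(A,J,w)$ of a weighting consists of

- the structure $A$, marked by $U$;
- the set $J$, marked by a unary relation $I$; and
- for all $i,\bar x,j$, a *block* of $w_i(\bar x,j)$ new elements $b$, each satisfying $T_i(b,\bar x,j)$.

Conversely, in any structure containing these relations, we read $A$ off $U$, read $J$ off $I$, and let $w_i(\bar x,j)$ be the number of $b$ with $T_i(b,\bar x,j)$.

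Every monomial then counts the tuples satisfying a quantifier-free formula. The formula has the summation variables, and one additional variable $b$ for each weight factor.

Write $p=p_+-p_-$, where $p_+$ and $p_-$ are sums of monomials, possibly with repetitions. Add the monomial $u$ to both sides. Then replace each of the two lists of monomials by two consecutive copies of itself. The equation $p_+=p_-$ is still equivalent to $p=0$. Let $\Lambda_+$ and $\Lambda_-$ be the disjoint unions of the sets of tuples counted by the monomials in the two lists. Thus $|\Lambda_\pm|=p_\pm$.

The vocabulary $\tau$ consists of the relations of islands, a unary relation $W$, a binary relation $F$, and one *link* relation for each entry of the two lists. A link relation connects an element of $W$ to a tuple counted by the corresponding monomial. The sentence $\alpha$ says:

- $U$ and $I$ are non-empty, and all weights are positive.
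- $F$ is the graph of an injective partial map from $W$ to $W$.
- The links define a bijection from the elements of $W$ without an $F$-predecessor to $\Lambda_+$, and a bijection from those without an $F$-successor to $\Lambda_-$.

The domain and the range of an injective partial map have the same size. Hence every model of $\alpha$ has $|\Lambda_+|=|\Lambda_-|$. By Lemma 6.2(1), this proves Theorem 6.1(1).

Now let $B$ be an island with $|\Lambda_+|=|\Lambda_-|$, and let $\mu\colon\Lambda_+\to\Lambda_-$ be a bijection. For $m\ge1$ we define a model $C_m(B,\mu)$ of $\alpha$. For each $\xi\in\Lambda_+$, add to $B$ a *wire*, that is, an $F$-path of $2m+2$ new elements of $W$. Link its first element to $\xi$ and its last element to $\mu(\xi)$. The $c$th elements of all wires form *column* $c$.

### 6.3. Eliminating the Certificate

*Proof of Theorem 6.1(2).* Let $\psi$ be order-invariant. Take $r,\Delta,L$ from Lemma 4.1 and $t,m_0$ from Lemma 4.2. Fix $m>\max\{m_0,2r\}$.

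**Claim 1.** *If $|\Lambda_+|\ge t$ and $\mu^{-1}\mu'$ is an even permutation, then $C_m(B,\mu)$ and $C_m(B,\mu')$ agree on $\psi$.*

*Proof.* As $t$ is odd, the $t$-cycles generate the alternating group on $\Lambda_+$. So we may assume that $\mu^{-1}\mu'$ is a $t$-cycle. Consider the $t$ wires it moves. For $1\le j\le m$, let $V_j$ consist of their elements in columns $j+1$ and $2m+2-j$. Let $V_0$ contain everything else. This is a layering.

Let $\theta$ permute the $t$ wires according to the cycle in columns $2,\dots,m$, and fix the other elements of $V_1\cup\dots\cup V_{m-1}$. Then $\theta$ is a twist, and $C_m(B,\mu)^\theta\cong C_m(B,\mu')$. Apply Lemma 4.2. ∎

An order of $B$ induces orders of $\Lambda_+$ and $\Lambda_-$, first by list entry and then lexicographically. If the two sets have the same size, the *ordered matching* is the order-preserving bijection between them.

**Claim 2.** *One can compute an FO+REG-sentence $\psi_1$ such that, for every ordered island $(B,<)$ with $|\Lambda_+|=|\Lambda_-|$ and ordered matching $\mu$,*
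$$(B,<)\models\psi_1\iff C_m(B,\mu)\models\psi.$$

*Proof.* This time we layer all wires. Let $V_0$ consist of $B$ and columns $1$ and $2m+2$. For $1\le j\le m$, let $V_j$ consist of columns $j+1$ and $2m+2-j$. Order $B$ first, followed by the columns
$$1,\ 2m+2,\ 2,\ 2m+1,\ \dots,\ m+1,\ m+2.$$
Order each column like $\Lambda_+$, which is the same as ordering it like $\Lambda_-$.

Every window of radius $r$ is obtained from $(B,<)$ by a lexicographic interpretation that depends only on its position. If the window does not contain $V_0$, represent all its columns by copies of $\Lambda_+$. If it contains $V_0$, then it misses $V_m$, since $m>2r$. Inside the window, the two halves of the wires are therefore not joined. Represent the columns of the first half by copies of $\Lambda_+$, and those of the second half by copies of $\Lambda_-$. All relations of the window, including the links, are then definable in $(B,<)$.

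By Lemma 2.1, each of the $m+1$ letters of the trace is determined by finitely many computable sentences about $(B,<)$. Let $\psi_1$ be the Boolean combination of these sentences which says that the trace belongs to $L$. ∎

**Claim 3.** *One can compute $P\ge t$ with the following property. If a block of an ordered island is an interval with at least $P$ elements, then inserting $P$ further elements into it does not change the truth value of $\psi_1$.*

*Proof.* Let the block belong to $i,\bar x,j$. Move it to the end of the order and delete its $T_i$-tuples. Use new unary relations to mark the block, the four entries of $(\bar x,j)$, and the elements that used to follow the block. The ordered island is recovered from this structure by a lexicographic interpretation depending only on $i$. Translate $\psi_1$ by Lemma 2.1, and apply Lemma 4.1 to the result.

The modified structure has a layering in which $V_0$ is everything outside the block and every block element is a layer of its own. If the block has $n$ elements, with $n$ above a computable bound, the trace has the form $v\,a^{n-c}v'$. Here $a$ is a letter, $c$ is a computable constant, and $v,a,v'$ do not depend on $n$.

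If the relevant monoid has $s$ elements, the truth value is therefore periodic in $n$ with period $s!$, beyond a computable threshold. Take for $P$ a sufficiently large common multiple of these periods for $i=1,\dots,k$. ∎

Apply Lemma 6.2(2) to $P$, obtaining $J$ and the residues $c(i,j)$. Fix an order of $J$, and number the elements within each block. An order $<$ of a base structure $A$ then induces an order of any island over $A$ with index set $J$. First comes $A$, then $J$, and then the blocks, in lexicographic order of $(i,\bar x,j)$.

Let $B^0(A)$ be the island in which the block of $i,\bar x,j$ has the unique size in $[P,2P)$ with residue $c(i,j)$. With its induced order, $B^0(A)$ is obtained from $(A,<)$ by a fixed lexicographic interpretation. By Lemma 2.1, we can compute a sentence $\psi^*$ which says that $\psi_1$ holds in it.

Now let $A\in\mathcal K$, and let $B$ be the island of a weighting given by Lemma 6.2(2). Then $|\Lambda_+|=|\Lambda_-|\ge u\ge P\ge t$. Each order $<$ of $A$ induces an order of $B$, and thus an ordered matching $\mu_<$. Applying Claim 3 to one block after another, and then Claim 2, we get
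$$(A,<)\models\psi^*\iff(B,<)\models\psi_1\iff C_m(B,\mu_<)\models\psi.$$

Each of $\Lambda_+$ and $\Lambda_-$ consists of two consecutive copies of one set. Changing the order of $A$ rearranges both copies in the same way, and so rearranges each of $\Lambda_+$ and $\Lambda_-$ by an even permutation. Hence any two of the matchings $\mu_<$ differ by an even permutation. By Claim 1, the right-hand side above does not depend on $<$. We may thus take $C:=C_m(B,\mu_<)$ for any fixed order $<$. ∎

## 7. Proof of the Main Theorem

### 7.1. From Graphs to Arbitrary Vocabularies

We first remove addition and pass to arbitrary vocabularies. The following lemma is a form of the known collapse results for Presburger arithmetic [2, 23]. We include a proof because we need it to be effective.

For $K\ge2$ and an ordered graph $G$ with $n$ vertices, let $G^{(K)}$ be the ordered graph on $\{0,\dots,K^{n+1}\}$ in which $K,K^2,\dots,K^n$ carry an order-preserving copy of $G$ and all other vertices are isolated.

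**Lemma 7.1.** *From an FO[+]-sentence $\psi$ one can compute $K$ and an FO-sentence $\psi^\circ$ such that, for every ordered graph $G$, we have $G\models\psi^\circ$ if and only if $G^{(K)}\models\psi$.*

*Proof.* Let $Q:=\{K,\dots,K^{n+1}\}$. Regard $\psi$ as a statement about $(\mathbb Z,<,+)$, expanded by $Q$ and the edge relation $E\subseteq Q^2$. To do so, bound its variables by $0$ and $\max Q$, and rewrite it so that $E$ is applied only to variables quantified over $Q$. Call quantifiers over $Q$ *active*.

We eliminate the other quantifiers from the inside out, allowing linear inequalities and congruences as atoms. Consider $\exists x\,\eta$, where all quantifiers of $\eta$ are active. As in quantifier elimination for Presburger arithmetic, we can rescale $x$ so that it has coefficient $\pm1$ wherever it occurs. Let $D$ be a common multiple of all moduli.

The inequalities compare $x$ with finitely many terms $v$ in the free variables and the active variables $\bar z$. Include the term 0 among them. Letting $\bar z$ range over $Q$ gives a finite set of thresholds. On each open interval cut out by these thresholds, the truth value of $\eta$ has period $D$ in $x$. So if there is a witness, there is one within distance $D$ of a threshold. Thus $\exists x\,\eta$ is equivalent to
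$$\bigvee_v\ \bigvee_{|d|\le D}\ \exists\bar z'\in Q\ \ \eta\bigl(v(\bar z')+d\bigr),$$
where $\bar z'$ is a tuple of fresh variables. This transformation does not depend on $Q$.

We end with a sentence whose quantifiers are all active. Choose $K$ divisible by all its moduli and larger than the sum of the absolute values of all its coefficients and constants. On $Q$, every congruence is then constant. Every inequality is determined by the order type of its arguments, since the largest power of $K$ with a non-zero total coefficient dominates.

We obtain an FO-sentence about $(Q,<,E)$. This structure is $G$ followed by one isolated vertex, and a case distinction eliminates the extra vertex. ∎

If $\psi$ is order-invariant, so is $\psi^\circ$, because the isomorphism type of the graph underlying $G^{(K)}$ does not depend on the order of $G$. For a sentence $\psi$ of FO+REG, we simply put $\psi^\circ:=\psi$.

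**Lemma 7.2.** *Let $\Psi$ be as in Theorem 3.2, and suppose that it covers FO. Given a vocabulary $\tau$ and an enumeration of $\Psi$, one can enumerate a set $\Psi_\tau$ of order-invariant FO+REG-sentences over $\tau$ that covers FO over $\tau$.*

*Proof.* Encode a $\tau$-structure $A$ as a graph $\Gamma(A)$ as follows. Take a vertex for each element and for each tuple of each relation. Join each tuple to its $j$th entry by a path of length two, for every $j$. Assign distinct numbers, all at least 2, to the finitely many kinds of vertices: elements, tuples of a given relation, and middle vertices for a given relation and position. Attach the corresponding number of leaves to each vertex.

An order of $A$ induces an order of $\Gamma(A)$ through a lexicographic interpretation. Conversely, $A$ is definable in $\Gamma(A)$ by order-free first-order formulae that are unaffected by additional isolated vertices.

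Let $\Psi_\tau$ consist of the sentences "$\psi^\circ$ holds in $\Gamma(A)$" for $\psi\in\Psi$, as provided by Lemma 2.1. All of them are order-invariant.

Let $\chi$ be an order-invariant FO-sentence over $\tau$. The graph property "the decoded structure is non-empty and satisfies $\chi$" is order-invariant first-order. It is therefore defined by some $\psi\in\Psi$. As the property ignores isolated vertices, $\psi^\circ$ defines it too. The corresponding member of $\Psi_\tau$ is equivalent to $\chi$. ∎

### 7.2. Reducing the Halting Problem

*Proof of Theorem 3.2.* Suppose that $\Psi$ covers FO. For a Turing machine $M$, started on the empty tape, let
$$\mathcal K_M:=\{A\mid\varphi\text{ is invariant on }A,\text{ or }M\text{ halts}\},$$
where $\varphi$ is the sentence from Section 5. This class is recursively enumerable, uniformly in $M$. Compute $\tau$ and $\alpha$ for $\mathcal K_M$ by Theorem 6.1, and let $\Psi_\tau$ be as in Lemma 7.2.

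**Claim.** *The machine $M$ does not halt if and only if $\psi^*$ fails to be order-invariant for some $\psi\in\Psi_\tau$.*

*Proof.* Suppose that $M$ halts. Then $\mathcal K_M$ contains all $\sigma$-structures. By Theorem 6.1(2), the sentence $\psi^*$ is order-invariant for every $\psi\in\Psi_\tau$.

Suppose that $M$ does not halt. Let $\chi:=\alpha\wedge\varphi^U$, where $\varphi^U$ is the relativisation of $\varphi$ to $U$. By Theorem 6.1(1), $\varphi$ is invariant on the base of every model of $\alpha$. Hence $\chi$ is an order-invariant FO-sentence, and it is equivalent to some $\psi\in\Psi_\tau$.

Let $A$ be any structure on which $\varphi$ is invariant. Then $A\in\mathcal K_M$, and we take $C$ as in Theorem 6.1(2). For every order $<$ of $A$,
$$(A,<)\models\psi^*\iff C\models\psi\iff C\models\chi\iff A\models\varphi.$$
By Theorem 5.1, $\psi^*$ is not order-invariant. ∎

A failure of order-invariance is witnessed by a finite structure with two orders, so it can be found by exhaustive search. By the claim, any enumeration of $\Psi$ therefore yields an enumeration of the machines that do not halt. Thus $\Psi$ is not recursively enumerable. Since the halting machines can be enumerated as well, the halting problem is decidable with an oracle for $\Psi$. ∎

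## 8. Conclusion

We have shown that the order-invariant first-order properties have no effective syntax. This holds even if the sentences of the syntax may be translated into first-order logic with addition, or into first-order logic with regular quantifiers. The obstacle is stronger than the undecidability of invariance: every sound effective method of proving invariance misses some property altogether.

Whether there is a logic for LOGSPACE or PTIME remains open. Our argument does not apply to DTC, which can follow the wires of a certificate. In fact, Theorem 3.2 cannot be extended even to FO[+,×] without proving that NE is not contained in the linear time hierarchy. The reason is an argument in the style of [6, 25]. Suitably padded, the statement that a given sentence fails to be invariant on some graph with $n$ vertices is in NE, with $n$ written in binary. If it were in the linear time hierarchy, it would be definable in bounded arithmetic [31]. From every sentence $\psi$ we could then compute an FO[+,×]-sentence saying that $\psi$ is invariant on all graphs of the present size. Conjoining this sentence with $\psi$ would give an effective syntax.

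Several questions remain in which no such barrier is apparent. Is there a logic for successor-invariant first-order logic? Does Theorem 3.2 hold if a single sentence may use both addition and regular quantifiers? Finally, the structures in our proof have unbounded degree and unbounded tree width. It would be interesting to know on which classes of graphs order-invariant first-order logic does have an effective syntax.
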